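\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\M}{\mathbf{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Diag}{\mathrm{Diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\Anc}{\operatorname{Anc}}
\newcommand{\one}{\mathbf{1}}

\title{Deciding Equality of Programmed String Diagrams:\\
A Complete Polynomial Invariant for Bounded Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Circuit description languages, such as Proto-Quipper-M and its recursive
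extension ECLNL, describe infinite families of string diagrams by finite
programs. We ask whether two programs describe the same family of morphisms of
the free symmetric monoidal category. For families defined by recursion over
trees, we show that this is decidable when the state of the recursion consists
of diagrams, and undecidable when it may contain functions on diagrams. The
algorithm rests on a compositional polynomial invariant, in a fixed number of
variables, that determines every diagram of bounded width. The same invariant
decides equivalence of MSO transductions whose outputs are port-numbered graphs
of bounded width. For diagrams with a single wire, a matrix trace suffices:
traces of $6\times6$ matrices separate cyclic words, and traces of $12\times12$
matrices separate the conjugacy classes of free groups. It follows that free
groups have polynomial conjugacy separability growth.
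\end{abstract}

\section{Introduction}\label{sec:introduction}

A circuit description language lets a short program stand for infinitely many
diagrams, one for each value of a parameter. Proto-Quipper-M~\cite{RS} does this
for the morphisms of an arbitrary symmetric monoidal category. Lindenhovius,
Mislove and Zamdzhiev~\cite{LMZ} gave it an abstract model and added recursion,
under the name ECLNL. Their stated motivation was to understand languages for
both constructing and analysing large families of string diagrams.

The first thing one wants to know about two such programs is whether they build
the same diagram for every value of the parameter. The programs may assemble
their diagrams from different pieces and in different orders, so the two
computations need not match step by step. If gates are interpreted by matrices of
a fixed size, Hilbert's basis theorem gives an algorithm. Equality of the diagrams
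themselves is equality under interpretations of \emph{all} finite
dimensions~\cite{HHP,Sel}, and this gives infinitely many conditions to check.

The obstacle is already visible in a loop of gates. A loop has no first gate, and
two programs may start building it at places that are arbitrarily far apart. An
invariant that sums over all starting places is compositional, but it may identify
different loops. For example, $\tr(AABBAB)=\tr(AABABB)$ for all $2\times2$
matrices~\cite{Sel}. A closed component of a diagram can be a ring of the same kind,
with many parallel wires and with no evident division into beads.

\paragraph{Our Results.}
We begin in Section~\ref{sec:wire} with diagrams that have a single wire. We show
that $6\times6$ matrices satisfy no identity between traces of two words other than
cyclic invariance (Theorem~\ref{thm:six}). In dimension 12 the same holds for words
with inverses (Theorem~\ref{thm:twelve}). Hence non-conjugate elements of length at
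most $n$ in a finitely generated free group stay non-conjugate in a quotient of
order polynomial in $n$.

Section~\ref{sec:model} contains the main construction. For every finite signature
and every $K$, we compute a formula of monadic second-order logic (MSO) whose
generating polynomial determines each diagram of width at most $K$ up to isomorphism
(Theorem~\ref{thm:complete}). The proof shows that a connected diagram either has a
bounded set of distinguished boxes, or has one of boundedly many distinguished
cohomology classes. Such a class arranges boxes around a cyclic group, and the
single-wire argument then applies.

In Section~\ref{sec:eclnl} we turn to programs. Equality of two ECLNL families is
decidable when their state consists of diagrams (Theorem~\ref{thm:decidable}). The
steps of the recursion may be arbitrary terminating higher-order programs, and they
may copy diagrams freely. The problem becomes undecidable as soon as the state may
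contain first-order functions on diagrams (Theorem~\ref{thm:undecidable}).

\paragraph{Related Work.}
Kissinger and Zamdzhiev~\cite{KZ} reason about context-free families of string
diagrams by rewriting. Decision procedures come from transducer theory. Equivalence
is decidable for MSO transductions on trees~\cite{EM}, and the method based on
Hilbert's basis theorem handles transducers that copy strings~\cite{SMK,BDSW}.

The closest earlier work is in two papers. Boiret, Pi\'orkowski and
Schmude~\cite{BPS} encode unordered forests injectively by polynomials and deduce
that equivalence is decidable for forest outputs. Boja\'nczyk and Schmude~\cite{BS}
study the open equivalence problem for MSO transductions on graphs of bounded
treewidth, and solve it for a relaxation of isomorphism. We follow the plan of these
papers: find a compositional polynomial invariant, then apply Hilbert's method. Our
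contribution is an invariant that is complete for isomorphism on all port-numbered
graphs of bounded width. We do not solve the problem for graphs without port numbers.

Our treatment of loops uses a theorem from crystallography, due to Gr\"unbaum and
Moore~\cite{GM} and to Pebody~\cite{Peb}: a rational function on a finite cyclic
group is determined up to translation by its correlations of order at most six. The
uncrossing of cuts in Section~\ref{sec:model} follows the classical theory of minimum
cuts~\cite{DKL,PQ}. Generating polynomials of MSO formulas, and their behaviour under
gluing, are treated in~\cite{Mak}.

Selinger~\cite{Sel} asks whether spaces of one fixed dimension are complete for the
graphical language. Theorem~\ref{thm:six} answers this for equations between two
loops. Horowitz~\cite{Hor} showed that $\mathrm{SL}_2$ traces fail to separate
conjugacy classes in free groups. Lawton, Louder and McReynolds~\cite{LLM} ask whether
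some fixed dimension suffices, and observe that this would give polynomial conjugacy
separability growth. We know of no earlier answer.

On the negative side, Xiao and Sun~\cite{XS} recently proved that equivalence of
higher-order recursion schemes is undecidable at order four. Our undecidability proof
is separate from theirs. It adapts ideas from~\cite{BDSW,BPS,DFS} to the scalars of a
monoidal category.

\section{Diagrams with a single wire}\label{sec:wire}

Write $\Z_n=\Z/n\Z$. A \emph{correlation of order $k$} of a function
$f=(f^1,\dots,f^m):\Z_n\to\Q^m$ is a number
\[
\sum_{x\in\Z_n}f^{j_1}(x+a_1)\cdots f^{j_k}(x+a_k),
\qquad a_i\in\Z_n,\quad 1\le j_i\le m.
\]
The next lemma is known. We include its proof because the rest of the paper depends
on it.

\begin{lemma}[\cite{GM,Peb}]\label{lem:deck}
If $f,g:\Z_n\to\Q^m$ have the same correlations of orders $1,\dots,6$, then $g$ is a
translate of $f$.
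\end{lemma}
\begin{proof}
Composing with a rational linear functional that is injective on the values of $f$
and $g$, we may assume $m=1$. Let $\omega$ be a primitive $n$-th root of unity, and let
$\hat f(b)=\sum_xf(x)\omega^{bx}$. The hypothesis gives
$\prod_i\hat f(b_i)=\prod_i\hat g(b_i)$ whenever $b_1+\dots+b_k=0$ and $k\le6$.
Taking $k=2$ shows that $\hat f$ and $\hat g$ have the same support $S=-S$. The
function $\chi=\hat g/\hat f$ on $S$ satisfies $\chi(-b)=\chi(b)^{-1}$. Therefore, for
elements of $S$,
\begin{equation}\label{eq:chi}
b_1+\dots+b_p=b'_1+\dots+b'_q\ \text{ and }\ p+q\le6
\quad\Longrightarrow\quad\textstyle\prod_i\chi(b_i)=\prod_j\chi(b'_j).
\end{equation}

Since $f$ is rational, $\hat f(ub)$ is a Galois conjugate of $\hat f(b)$ for each unit
$u$. So if $b\in S$, then all generators of $H=\langle b\rangle$ lie in $S$. By the
Chinese remainder theorem, every element of $2H$ is a sum of two generators of $H$.
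Every other element of $H$ is then a sum of three. Define $\chi_H(x)$ as the product
of the values of $\chi$ over such a sum for $x$. This is well defined
by~\eqref{eq:chi}, and $\chi_H(0)=1$.

For a generator $b$, at least one of $x$ and $x+b$ lies in $2H$. Thus~\eqref{eq:chi}
gives $\chi_H(x+b)=\chi_H(x)\chi(b)$. It follows that $\chi_H$ is a character of $H$
that agrees with $\chi$ on generators. Write $\chi_H(x)=\omega^{t_Hx}$, with $t_H$
defined modulo $|H|$.

By~\eqref{eq:chi}, any two of these characters agree on $H\cap H'$. Hence
$t_H\equiv t_{H'}$ modulo $\gcd(|H|,|H'|)$, and there is one $t$ congruent to every
$t_H$. Then $\hat g(b)=\omega^{tb}\hat f(b)$ for all $b$, which proves the lemma.
\end{proof}

For a word $w=a_1\cdots a_n$ and matrices $M_a$, write $M_w=M_{a_1}\cdots M_{a_n}$.

\begin{theorem}\label{thm:six}
Let $w,w'$ be non-empty words. If $\tr M_w=\tr M_{w'}$ for all complex $6\times6$
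matrices $M_a$, then $w'$ is a cyclic shift of $w$.
\end{theorem}
\begin{proof}
Padding with zeros, we get the identity in every dimension $k\le6$. Dimension one
shows that the words have the same length $n$. In dimension $k$, take
\[
M_a=\sum_{i\in\Z_k}\bigl(x_i\,e_{i,i}+y_{a,i}\,e_{i,i+1}\bigr),
\]
where the $e_{i,j}$ are matrix units and $x_i,y_{a,i}$ are indeterminates. The trace
of $M_w$ is a sum over closed walks. Suppose $\sum_i(g_i+1)=n$. The coefficient of
$\prod_iy_{a_i,i}\,x_i^{g_i}$ counts the positions $p\in\Z_n$ such that, for
$i=1,\dots,k$, the letter of $w$ at position $p+\sum_{l=2}^i(g_l+1)$ is $a_i$.

So the traces determine the number of cyclic occurrences of each pattern of at most
six letters at distinct, prescribed offsets. Let $f(x)$ be the standard basis vector
indexed by the letter of $w$ at $x$. Each correlation of $f$ of order at most six is
either zero or one of these numbers. Lemma~\ref{lem:deck} applies.
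\end{proof}

\begin{theorem}\label{thm:twelve}
Let $F$ be a free group of finite rank. If $w,w'\in F$ satisfy
$\tr\rho(w)=\tr\rho(w')$ for all $\rho:F\to\mathrm{GL}_{12}(\mathbb C)$, then $w$ and
$w'$ are conjugate.
\end{theorem}
\begin{proof}
Let $x$ range over the generators and their inverses, and write $\bar x$ for $x^{-1}$.
Choose pairwise non-parallel vectors $v_x\in\mathbb C^2$. Let $E_x$ be the projection
onto the line of $v_x$ along $v_{\bar x}$. Then $E_x+E_{\bar x}=1$ and
$E_xE_{\bar x}=0$. Choose $P_x\in\mathrm{GL}_6(\mathbb C)$ independently for all $x$,
including inverses, and put
\[
\rho(x)=\epsilon^{-1}E_x\otimes P_x+\epsilon\,E_{\bar x}\otimes P_{\bar x}^{-1},
\qquad\epsilon\neq0.
\]
Multiplying out gives $\rho(x)\rho(\bar x)=1$, so $\rho$ is a representation.

We may assume that $w$ and $w'$ are cyclically reduced. If $w$ has length $n\ge1$, then
$\tr\rho(w)$ is a Laurent polynomial in $\epsilon$ with no term below $\epsilon^{-n}$.
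The coefficient of $\epsilon^{-n}$ is $\tr E_w\cdot\tr P_w$. Moreover $\tr E_w\neq0$,
because $E_xv_y\neq0$ whenever $y\neq\bar x$.

Taking all $P_x=1$ shows that $w$ and $w'$ have the same length. If this length is
positive, it also shows $\tr E_w=\tr E_{w'}$. Hence $\tr P_w=\tr P_{w'}$ for all
invertible $P_x$, and by density for all $P_x$. By Theorem~\ref{thm:six}, $w'$ is a
cyclic shift of $w$.
\end{proof}

The same proof works in $\mathrm{SL}_{13}$. Add the $1\times1$ block
$\det\rho(x)^{-1}$, which does not depend on $\epsilon$.

\begin{corollary}
In a free group of finite rank, two non-conjugate elements of length at most $n$ have
non-conjugate images in a finite quotient of order $O(n^{144})$.
\end{corollary}
\begin{proof}
Send the generators to generic $12\times12$ matrices, and let $d$ be the product of
their determinants. Then $R=d^{\,n+1}(\tr\rho(w)-\tr\rho(w'))$ is a non-zero integer
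polynomial of degree $O(n)$, with coefficients of size $2^{O(n)}$. By Chebyshev's
estimates, there is a prime $p=O(n)$ with $p>\deg R$ and $R\not\equiv0\pmod p$. So $R$
is non-zero at some point over $\mathbb F_p$. That point is a homomorphism to
$\mathrm{GL}_{12}(\mathbb F_p)$ under which $w$ and $w'$ have different traces.
\end{proof}

\section{A polynomial model of string diagrams}\label{sec:model}

\subsection{Nets and their polynomials}

Fix a finite signature of wire types and gates, and let $\M$ be the free strict
symmetric monoidal category on it. Number the ports of each gate, counting inputs and
outputs together.

\begin{definition}
A \emph{net} is a finite set $V$ of \emph{boxes}, each labelled by a gate, together
with a perfect matching on the ports of all the boxes. The matched pairs are its
\emph{edges}. For $A\subseteq V$, let $\delta(A)$ be the number of edges with exactly
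one end in $A$.

A net has \emph{width at most $K$} if its boxes are the leaves of a rooted tree, with
at most two children per node, such that the set $A$ of leaves below any node has
$\delta(A)\le K$.
\end{definition}

This is carving width. Since degrees are bounded, a class of nets has bounded width
exactly when it has bounded treewidth. The components of a net inherit its bound on
width. A morphism $I\to I$ of $\M$ is an acyclic net, and two such morphisms are equal
exactly when the nets are isomorphic~\cite{JS}. In this section nets need not be
acyclic, and connected nets are non-empty.

We view a net as a relational structure on $V$. For port numbers $i,j$, the relation
$E_{ij}(u,v)$ says that port $i$ of $u$ is matched with port $j$ of $v$. Each gate gives
the relation consisting of the pairs $(v,v)$ with $v$ labelled by that gate. A
\emph{dart} is an edge with an orientation. It is specified by its tail and a port
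number, so MSO formulas can quantify over sets of darts.

\begin{definition}
The \emph{polynomial} of an MSO formula $\varphi(X_1,\dots,X_r)$ on a net $G$ is
\[
P_\varphi(G)=\sum_{G\models\varphi(A_1,\dots,A_r)}x_1^{|A_1|}\cdots x_r^{|A_r|}.
\]
\end{definition}

\begin{theorem}[Completeness]\label{thm:complete}
Given the signature and $K\ge1$, one can compute an MSO formula $\psi$ with the
following property. If $G$ is a net of width at most $K$ and $G'$ is any net, then
$P_\psi(G)=P_\psi(G')$ if and only if $G\cong G'$.
\end{theorem}

The proof occupies the rest of this section, throughout which $K$ is fixed.

\subsection{Weights and codes}

We first describe what can be read from these polynomials. Let
$\varphi(\bar Y,\bar X)$ be a formula. A \emph{weight of shape $\varphi$} is a function
of a connected net $G$ and a tuple $\bar B$ of sets of boxes, called \emph{parameters},
of the form
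\[
w(G,\bar B)=\sum_{\bar A\,:\,G\models\varphi(\bar B,\bar A)}h(|\bar B|,|\bar A|).
\]
Here $h$ is an \emph{arbitrary} integer-valued function of the sizes of the sets. A
single box is treated as a singleton set. Weights have the following properties.
\begin{enumerate}
\item The indicator of an MSO property of the parameters is a weight. So is any integer
function of their sizes.
\item Products and sums of weights are weights. For a product, take the conjunction of
the shapes with disjoint variables $\bar X$. For a sum, add a variable, equal to
$\emptyset$ or $V$, that selects the summand, and require the unused variables to be empty.
\item Summing a weight over all values of some parameters gives a weight.
\item A weight of shape $\varphi$ without parameters is a linear function of $P_\varphi(G)$.
\end{enumerate}
In each construction the new shape depends only on the old shapes, and not on the
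functions $h$. We shall fix a finite list of shapes in advance, and choose the functions
$h$ after seeing the net $G$.

\begin{lemma}\label{lem:code}
There is a weight $N(G,u)$, with one box $u$ as parameter, such that for connected nets,
$N(G,u)=N(G',u')$ implies $G\cong G'$.
\end{lemma}
\begin{proof}
A simple path from $u$ is determined by the sequence of ports through which it leaves
successive boxes. Order these sequences lexicographically, with prefixes first. Order
the boxes by comparing their least simple paths from $u$. This is a linear order. It is
MSO-definable from $u$: a path is a set of darts, and two paths are compared at the box
where they first diverge.

Let $r(v)$ be the number of boxes before $v$, which is the size of a definable set. Put
\[
N(G,u)=\sum_R\ \sum_{(v,w)\in R}2^{\langle R,\,r(v),\,r(w)\rangle},
\]
where $R$ ranges over the relations of the structure, and $\langle-\rangle$ is a fixed
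injection into $\mathbb N$. This is a weight. Its binary expansion lists the whole
structure, with each box named by its rank.
\end{proof}

It is therefore enough to find one value of $N$ that $G$ and $G'$ share. Weights only
give us sums over boxes, and the next lemma extracts a value from such sums.

\begin{lemma}\label{lem:moments}
Let $(z_i)_{i\in I}$ and $(z'_i)_{i\in I'}$ be finite families in $\Q^m$. Suppose that
the first is non-empty and takes at most $B$ distinct values. If
$\sum_Iq(z_i)=\sum_{I'}q(z'_i)$ for all monomials $q$ of degree at most $2B$, then the
two families share a value.
\end{lemma}
\begin{proof}
Taking $q=1$ shows that $I'$ is non-empty. Let $q(z)=\prod_a\|z-a\|^2$, where $a$ ranges
over the values of the first family. Then $\sum_{I'}q(z'_i)=0$, so every $z'_i$ is one
of these values.
\end{proof}

\subsection{Cuts and rings}

Define constants
\[
\varepsilon_j=\tfrac13(100K)^{j-K}\quad(0\le j\le K),\qquad
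\gamma=\frac{\varepsilon_0}{2K},\qquad L=2^{\lceil3K/\gamma\rceil+1}.
\]
In this subsection $G$ is a connected net of width at most $K$, with $n\ge1/\gamma$ boxes.

Let $X$ be a set of at least two boxes. Some node of the tree witnessing the width has
between $|X|/3$ and $2|X|/3$ elements of $X$ below it. To find one, start at the root and
move to the child with more elements of $X$ until at most $2|X|/3$ remain.

\begin{lemma}\label{lem:types}
The sets $A$ with $\delta(A)\le K$ can be divided into at most $L$ \emph{types}, so that
sets of the same type have symmetric difference of size at most $\varepsilon_0n$.
\end{lemma}
\begin{proof}
Starting from $V$, repeatedly split a part with more than $\gamma n$ boxes at a node as
above. Every part produced has more than $\gamma n/3$ boxes, so there are fewer than
$3/\gamma$ splits. Each split cuts at most $K$ edges. Deleting these edges leaves at most
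$3K/\gamma+1$ components, each with at most $\gamma n$ boxes.

Let the type of $A$ be the set of components contained in $A$. At most $K$ components
meet both $A$ and its complement. So two sets of the same type differ only within $2K$
components, and $2K\gamma n=\varepsilon_0n$.
\end{proof}

Let $\kappa(j)$ be the maximum of $\min(|A|,n-|A|)$ over all $A$ with $\delta(A)\le j$.
Then $\kappa(0)=0$ and $\kappa(K)\ge n/3$. Let $\lambda$ be the least $j$ with
$\kappa(j)\ge\varepsilon_jn$, so that $1\le\lambda\le K$. Put $s=\varepsilon_{\lambda-1}n$.
By the minimality of $\lambda$,
\begin{equation}\label{eq:gap}
|A|\ge s\ \text{ and }\ |V\setminus A|\ge s\quad\Longrightarrow\quad\delta(A)\ge\lambda.
\end{equation}
Call $A$ \emph{tight} if $\delta(A)=\lambda$ and both $A$ and its complement have at least
$s$ boxes. Since $\varepsilon_\lambda n=100Ks$, there is a tight set whose size $\theta$
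satisfies $100Ks\le\theta\le n/2$.

The inequality $\delta(A\cap B)+\delta(A\cup B)\le\delta(A)+\delta(B)$, together
with~\eqref{eq:gap}, gives the following rule, which we call \emph{uncrossing}. If $A,B$
are tight, and both $A\cap B$ and $V\setminus(A\cup B)$ have at least $s$ boxes, then
$A\cap B$ and $A\cup B$ are tight.

\begin{definition}
A \emph{ring} is an ordered partition $(Q_0,Q_1,Q_2)$ of $V$ with $\delta(Q_i)=\lambda$
and $|Q_i|\ge4s$ for each $i$.
\end{definition}

Exactly $\lambda/2$ edges join any two parts of a ring. We first treat nets that have no
ring.

\begin{proposition}\label{prop:noring}
Suppose $G$ has no ring. Then there is a number $\mu$ with the following property.
Consider the tuples $(A_1,\dots,A_\lambda)$ with $\delta(A_i)=\lambda$, $|A_i|=\theta$ and
$|\bigcup_iA_i|=\mu$. Such tuples exist, their unions are tight, and there are at most $L$
distinct unions.
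\end{proposition}
\begin{proof}
Let $A,B$ be tight sets of size $\theta$. Suppose $|A\cap B|\ge4s$ and
$|A\setminus B|\ge4s$. Then $B\setminus A$ and $V\setminus(A\cup B)$ also have at least
$4s$ boxes, since $\theta\le n/2$. Uncrossing $A$ with $B$, and with $V\setminus B$, shows
that $(A\cap B,A\setminus B,V\setminus A)$ is a ring. This is excluded.

So either $|A\setminus B|<4s$, in which case we call $A$ and $B$ \emph{close}, or
$|A\cap B|<4s$. Since $\theta\ge12s$, closeness is an equivalence relation. Sets of the
same type are close, so there are at most $L$ classes.

A union of $i\le\lambda+1$ members of one class has size at most $\theta+4(i-1)s$. By
induction on $i$ and uncrossing, it is tight. Let $U$ be a union of $\lambda+1$ members.
For each of the $\lambda$ edges leaving $U$, choose one of these members that contains its
inner end. Let $U'\subseteq U$ be the union of the chosen members. All $\lambda$ of these
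edges leave $U'$, and $U'$ is tight, so no other edge leaves $U'$. Therefore no edge
leaves $U\setminus U'$, and $U=U'$ by connectedness. It follows by induction that the
union of a whole class is a union of $\lambda$ of its members, with repetitions allowed.

Let $\mu$ be the largest size of the union of a class, so $\mu\le\theta+4\lambda s$. In a
tuple as in the statement, any two sets share at least $\theta-4\lambda s\ge4s$ boxes.
They therefore lie in one class. By the maximality of $\mu$, their union is the union of
that class.
\end{proof}

A net may have very many rings, but we now show that they give few cohomology classes. A
\emph{cocycle} is an integer function $c$ on darts that changes sign when a dart is
reversed. Its norm $\|c\|$ is the sum of $|c|$ over the edges. For $f:V\to\Z$, the
\emph{coboundary} $df$ takes the value $f(w)-f(v)$ on a dart from $v$ to $w$. Two cocycles
are \emph{cohomologous} if they differ by a coboundary.

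For a partition $Q=(Q_0,Q_1,Q_2)$, let $c_Q$ be $1$ on darts from $Q_0$ to $Q_1$, $-1$ on
their reverses, and $0$ elsewhere.

\begin{proposition}\label{prop:ring}
If $Q$ is a ring, then $c_Q$ is not a coboundary. The cocycles $c_Q$ of all rings of $G$
lie in at most $L^3$ cohomology classes.
\end{proposition}
\begin{proof}
Suppose $c_Q=df$. Every edge leaving a set $\{f\le t\}$ joins $Q_0$ to $Q_1$, so there are
fewer than $\lambda$ such edges. By~\eqref{eq:gap}, this set or its complement has fewer
than $s$ boxes. Let $t$ be least with $|\{f\le t\}|\ge s$. Then $f=t$ on all but fewer
than $2s$ boxes.

Put $X_i=Q_i\cap\{f=t\}$. By~\eqref{eq:gap}, $\delta(X_i)\ge\lambda$. Since $f$ is
constant along edges inside $Q_i$, every edge leaving $X_i$ also leaves $Q_i$. Hence all
$\lambda$ edges leaving $Q_i$ have their inner ends in $X_i$. An edge from $Q_0$ to $Q_1$
thus has $f=t$ at both ends, which contradicts $c_Q=df$.

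For the second statement, let $Q,Q'$ be rings such that $Q_i$ and $Q'_i$ have the same
type for each $i$. Then $|Q_i\cap Q'_i|\ge3s$. We show that $c_Q$ and $c_{Q'}$ are
cohomologous.

\emph{Claim. If $\{i,j,l\}=\{0,1,2\}$, then no edge between $Q'_i$ and $Q'_j$ has an end
in $Q_l$. The same holds with $Q$ and $Q'$ exchanged.}

Put $X=Q'_i\setminus Q_l$ and $Y=Q'_j\setminus Q_l$. By~\eqref{eq:gap},
$\delta(X),\delta(Y)\ge\lambda$. The set $X\cup Y$ is the complement of $Q_l\cup Q'_l$,
which is tight by uncrossing. So the number of edges between $X$ and $Y$ is
\[
\tfrac12\bigl(\delta(X)+\delta(Y)-\delta(X\cup Y)\bigr)\ge\lambda/2.
\]
These are therefore all the edges between $Q'_i$ and $Q'_j$, which proves the claim.

Now let $f=\one_{Q_0\cap Q'_1}-\one_{Q_1\cap Q'_0}$ and $W=V\setminus(Q_2\cup Q'_2)$. On
$W$ we have $f=\one_{Q'_1}-\one_{Q_1}$, so $c_{Q'}-c_Q=df$ on edges inside $W$.

On an edge with an end outside $W$, both $c_Q$ and $c_{Q'}$ vanish by the claim. Also
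$f=0$ outside $W$. Suppose $v\in W\cap Q_i$ has a neighbour in $Q_2$. By the claim,
$v\notin Q'_{1-i}$, so $v\in Q'_i$ and $f(v)=0$. The case of a neighbour in $Q'_2$ is
symmetric. Hence $df$ also vanishes on these edges, and $c_{Q'}-c_Q=df$ everywhere.
\end{proof}

\subsection{Positions on a ring}

In this subsection $G$ is any connected net, with $n$ boxes, and $c$ is a cocycle with
$\|c\|\le K$. Call $f:V\to\Z$ \emph{optimal} if it minimises $\|c+df\|$.

Optimal functions are closed under adding constants. They are also closed under pointwise
maximum and minimum. Indeed, on each dart the values of $d\max(f,g)$ and $d\min(f,g)$ lie
between those of $df$ and $dg$ and have the same sum. By convexity,
\[
\|c+d\max(f,g)\|+\|c+d\min(f,g)\|\le\|c+df\|+\|c+dg\|.
\]

An optimal $f$ has $\|df\|\le2K$. So if it vanishes at some box, all its values lie in
$[-2K,2K]$. For each box $v$ there is therefore a pointwise least optimal function $f_v$
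with $f_v(v)=0$. Define
\[
c_v=c+df_v,\qquad\pos(v)=\sum_{w\in V}f_v(w)\in\Z_n.
\]
Let $\Anc(v)$ be the set of ends of the edges on which $c_v\neq0$. We call these boxes the
\emph{anchors} of $v$.

\begin{lemma}\label{lem:positions}
\begin{enumerate}
\item The level sets of $f_v$ and the set $\Anc(v)$ are MSO-definable from $c$ and $v$.
The position $\pos(v)$ is a function of the sizes of these level sets.
\item Replacing $c$ by a cohomologous cocycle leaves each $\Anc(v)$ unchanged, and adds a
constant to $\pos$.
\item If $c$ is not a coboundary, then every $\Anc(v)$ is non-empty.
\item For each $x\in\Z_n$, the union of the sets $\Anc(v)$ with $\pos(v)=x$ has at most
$4K^2$ boxes.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A function with values in $[-2K,2K]$ is a tuple of $4K+1$ sets. For each $\nu\le K$,
the condition $\|c+df\|=\nu$ is first-order. Optimality and leastness are expressed by
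quantifying over such tuples.

(2) Replacing $c$ by $c+dg$ replaces $f_v$ by $f_v-g+g(v)$. This leaves $c_v$ unchanged,
and it changes $\pos(v)$ by $-\sum_wg(w)$ modulo $n$.

(3) If $\Anc(v)$ is empty, then $c=-df_v$.

(4) Let $v_1,\dots,v_m$ have position $x$ and pairwise distinct cocycles $c_{v_i}$. Each
$\Anc(v_i)$ has at most $2K$ boxes, so it suffices to show $m\le2K$. We may assume $m\ge2$.

Choose integers $t_i$ so that the functions $g_i=f_{v_i}+t_i$ all have the same sum. They
are distinct, and so they are pairwise incomparable. Also $g_i$ is the least optimal
function whose value at $v_i$ is at least $t_i$. Hence $g_j(v_i)<g_i(v_i)$ for $j\neq i$.
The sets
\[
X_i=\{w: g_j(w)<g_i(w)\text{ for all }j\neq i\}
\]
are therefore non-empty and pairwise disjoint. Let $g=\max_ig_i$, which is optimal. So is
\[
g-\one_{X_i}=\max\bigl(g-1,\ \max_{j\neq i}g_j\bigr).
\]
If $c+dg$ vanished on every edge leaving $X_i$, then subtracting $\one_{X_i}$ would raise
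the norm by $\delta(X_i)>0$. So each $X_i$ contains an end of an edge on which $c+dg\neq0$.
There are at most $2K$ such ends.
\end{proof}

\subsection{Completeness}

\begin{proposition}\label{prop:connected}
One can compute a finite list of formulas with the following property. If $G$ and $G'$ are
connected nets, $G$ has width at most $K$, and their polynomials agree for all formulas in
the list, then $G\cong G'$.
\end{proposition}
\begin{proof}
We use several weights without parameters, and the list consists of their shapes. Each
shape depends only on the signature, on $K$, on a value of $\lambda\le K$, and on exponents
bounded in terms of $K$. The list is therefore finite and computable. The numbers
$n,s,\theta,\mu$ are those of $G$, and they enter only through the functions $h$. Counting
boxes is one of our weights, so both nets have $n$ boxes. By Lemma~\ref{lem:code}, it
suffices to find a value of $N$ that they share.

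\emph{Case 1: $n<1/\gamma$.} Use the weights $\sum_uN(-,u)^j$ for $j\le2\lceil1/\gamma\rceil$,
and apply Lemma~\ref{lem:moments}.

\emph{Case 2: $n\ge1/\gamma$ and $G$ has no ring.} In either net, consider the pairs
$(\bar A,u)$ such that $\bar A$ satisfies the conditions of Proposition~\ref{prop:noring},
and $u$ is the inner end of an edge leaving $\bigcup_iA_i$. In $G$ such pairs exist, and at
most $KL$ distinct boxes $u$ occur. The sums $\sum_{(\bar A,u)}N(-,u)^j$, for $j\le2KL$,
are weights. Apply Lemma~\ref{lem:moments}.

\emph{Case 3: $n\ge1/\gamma$ and $G$ has a ring.} In either net, call an ordered partition
$Q$ into three sets \emph{admissible} if $\delta(Q_i)=\lambda$ and $|Q_i|\ge4s$ for all
$i$. Then $\|c_Q\|\le K$, so $c_Q$ defines positions and anchors. Put
\[
\Phi_Q^j(x)=\sum_{v:\ \pos(v)=x}\ \ \sum_{u\in\Anc(v)}N(-,u)^j
\qquad(x\in\Z_n,\ 0\le j\le8K^2).
\]
Let $D_Q$ be the vector of all correlations of orders $1,\dots,6$ of the function
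$\Phi_Q=(\Phi_Q^j)_j$. Its coordinates are the numbers
\[
\sum_{v_1,\dots,v_k}\ \ \sum_{u_i\in\Anc(v_i)}
\bigl[\pos(v_1)-a_1=\dots=\pos(v_k)-a_k\bigr]\ \prod_{i=1}^kN(-,u_i)^{j_i},
\]
where the bracket is $1$ if the condition holds and $0$ otherwise.

By Lemma~\ref{lem:positions}(1), each coordinate is a weight with parameter $Q$. To see
this, include the level sets of the $f_{v_i}$ among the summation variables; the bracket is
then a function of their sizes. The shape depends on $k$ and the $j_i$, but not on $n$ or
the $a_i$. So for each monomial $q$ of degree at most $2L^3$, the sum of $q(D_Q)$ over all
admissible $Q$ is a weight, and only finitely many shapes arise.

Correlations are invariant under translation. By Lemma~\ref{lem:positions}(2), $D_Q$
depends only on the cohomology class of $c_Q$. By Proposition~\ref{prop:ring}, it takes at
most $L^3$ values in $G$. Lemma~\ref{lem:moments} now gives admissible partitions $Q$ of
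$G$ and $Q'$ of $G'$ with $D_Q=D_{Q'}$. By Lemma~\ref{lem:deck}, $\Phi_{Q'}$ is a translate
of $\Phi_Q$.

By Proposition~\ref{prop:ring} and Lemma~\ref{lem:positions}(3), there is an $x$ with
$\Phi_Q^0(x)>0$. Choose $x'$ with $\Phi_{Q'}(x')=\Phi_Q(x)$. These two vectors are the power
sums, up to degree $8K^2$, of two families of values of $N$, one from $G$ and one from $G'$.
The first family is non-empty, and it takes at most $4K^2$ values by
Lemma~\ref{lem:positions}(4). A final application of Lemma~\ref{lem:moments} gives a shared
value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
Let $\varphi_1,\dots,\varphi_m$ be the list from Proposition~\ref{prop:connected}, written
with disjoint sets of variables. For a connected net $C$, put
\[
P(C)=t_0^{|C|}+\sum_{i=1}^mt_i^{|C|}\,P_{\varphi_i}(C),
\]
where the $t_i$ are new indeterminates. As in the construction of sums of weights,
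$P=P_\varphi$ for a single formula $\varphi(\bar X)$. The polynomial $P(C)/|C|$ determines
$|C|$, and hence all the $P_{\varphi_i}(C)$.

Let $\psi(Z,\bar X)$ say that each connected component $C$ satisfies one of two conditions:
\begin{itemize}
\item $Z\cap C$ is a singleton and the sets $\bar X$ miss $C$; or
\item $Z\cap C$ is empty and $\varphi(\bar X\cap C)$ holds in $C$.
\end{itemize}
Then $P_\psi(G)=\prod_C\bigl(|C|\,z+P(C)\bigr)$. Its roots as a polynomial in $z$ give the
multiset of the values $P(C)/|C|$. If $P_\psi(G)=P_\psi(G')$, then
Proposition~\ref{prop:connected} matches the components of $G$ with isomorphic components of
$G'$. The converse is clear.
\end{proof}

\section{Families in the ECLNL calculus}\label{sec:eclnl}

\subsection{Syntax and semantics}

We use the ECLNL calculus with recursion, as defined in~\cite{LMZ}, over the free category
$\M$. Its only constants are the boxed gates. A closed value of type $\Diag(T,U)$ is a boxed
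diagram, and we identify it with a morphism $T\to U$ of $\M$. Such values are intuitionistic,
so programs may copy and discard them. They can also be composed, by the term
\[
\mathrm{box}_T\bigl(\mathrm{lift}\ \lambda w^T.\ \mathrm{apply}(n,\mathrm{apply}(m,w))\bigr),
\]
and tensored in a similar way.

The types of \emph{order 0} are built from $I$ and the types $\Diag(T,U)$ using $+$ and
$\otimes$. For types of \emph{order 1}, we also allow the building blocks $!(P\multimap R)$,
where $P$ and $R$ have order 0.

\begin{definition}
Let $\Gamma$ be a finite ranked alphabet. A \emph{family} over $\Gamma$ with \emph{state}
$\Sigma$ and interface $(T,U)$ consists of closed, label-free terms
\[
m_a:\Sigma^{\otimes r}\multimap\Sigma\quad(a\in\Gamma\text{ of rank }r),
\qquad\mathit{out}:\Sigma\multimap\Diag(T,U).
\]
The state at a tree $a(t_1,\dots,t_r)$ is the value returned by $m_a$ on the states at
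$t_1,\dots,t_r$. The \emph{member} at a tree $t$ is the boxed diagram returned by
$\mathit{out}$ on the state at $t$. The family is \emph{total} if all these evaluations
terminate. Two total families with the same alphabet and interface are \emph{equal} if they
have the same member at every tree.
\end{definition}

Trees include numbers, tuples of numbers and lists as special cases. A family is what the
calculus computes when a Church-encoded tree is applied to the terms $m_a$. These terms may
use higher-order functions and $\mathrm{rec}$ internally. If they do not use $\mathrm{rec}$,
the family is total~\cite{RS}.

\subsection{Deciding equality}

We use two known results. The first is the effective composition theorem for
MSO~\cite{Mak,CE}. For fixed quantifier rank and a fixed number of set parameters, the MSO
theories of structures range over a finite computable set. The theory of a disjoint union is
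computable from the theories of its parts. The theory after a quantifier-free redefinition of
the relations is computable from the theory before it.

The second is Hilbert's method~\cite{SMK,BPS}. Consider a deterministic bottom-up tree
automaton with finitely many states and finitely many registers over $\Q[x_1,\dots,x_r]$,
whose register updates and outputs are polynomial maps. It is decidable whether two such
automata have the same output on every tree.

\begin{lemma}\label{lem:bilinear}
Let $\psi$ be an MSO formula. One can effectively assign to each morphism $D:T\to U$ of $\M$
a vector $\mathbf v(D)$ of polynomials, whose length depends only on $\psi$, $T$ and $U$, so
that:
\begin{enumerate}
\item $\mathbf v(D'\circ D)$ and $\mathbf v(D\otimes D')$ are computable bilinear functions of
$\mathbf v(D)$ and $\mathbf v(D')$;
\item for $D:I\to I$, the polynomial $P_\psi(D)$ is a computable linear function of
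$\mathbf v(D)$.
\end{enumerate}
\end{lemma}
\begin{proof}
View $D$ as a structure on its boxes. Add unary predicates that record which ports are wired
to which inputs and outputs of $D$. As further finite data, record which inputs are wired
directly to which outputs. Composition and tensor are then disjoint unions followed by
quantifier-free redefinitions.

Index $\mathbf v(D)$ by pairs consisting of this finite data and a theory of the quantifier
rank of $\psi$. The entry at an index is the sum of $\prod_ix_i^{|A_i|}$ over the tuples
$\bar A$ for which $(D,\bar A)$ has that index. Sizes add under disjoint union, so the
composition theorem gives (1). For (2), add the entries whose theory contains $\psi$.
\end{proof}

\begin{theorem}[Decidability]\label{thm:decidable}
There is an algorithm that, given a finite signature and two total families with states of
order 0, decides whether the families are equal.
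\end{theorem}
\begin{proof}
We first extract a finite description of each family. The \emph{skeleton} of a value of order
0 is obtained by replacing its boxed diagrams with distinct new gates. Up to the names of these
gates, a type of order 0 has finitely many skeletons.

No evaluation rule inspects a diagram, except for the labels on its boundary. The rules build
new diagrams only by composition, tensor and relabelling. So substituting diagrams for gates
sends evaluations to evaluations. For the same reason, evaluation on a tuple of skeletons
terminates whenever it terminates on some instance of that tuple.

Starting with the letters of rank $0$, evaluate the terms $m_a$ on all tuples of skeletons
found so far, using disjoint new gates for different arguments. Continue until no new skeleton
appears, and then evaluate $\mathit{out}$ on each skeleton. Every skeleton found is that of the
state at some tree, so all these evaluations terminate by totality.

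We obtain a finite tree automaton whose states are skeletons and whose registers hold diagrams.
Each update and each output is a fixed expression in the registers, built from gates,
identities and symmetries by $\circ$ and $\otimes$. Add two new gates $I\to T$ and $U\to I$,
and compose every output with them. Two members are equal exactly when the resulting nets are
isomorphic.

Each of these nets is the value of an expression obtained by substituting the finitely many
fixed expressions into one another. The interfaces of its subexpressions thus come from a
finite computable list. Let $K\ge1$ bound the number of wires in any of them. The parse tree of
the expression, with the subexpressions that contain no boxes removed, shows that the net has
width at most $K$.

Compute $\psi$ from Theorem~\ref{thm:complete}, and replace each register $D$ by the vector
$\mathbf v(D)$. By Lemma~\ref{lem:bilinear}, the updates become polynomial maps, and the output
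becomes $P_\psi$ of the net. The families are equal exactly when the two resulting automata
have the same outputs. Hilbert's method decides this.
\end{proof}

The same invariant solves the problem of~\cite{BS} for port-numbered outputs, whether acyclic
or not.

\begin{corollary}
Given $K$ and two total parameterless MSO transductions from finite ranked trees to nets of
width at most $K$, one can decide whether their outputs are isomorphic on every input.
\end{corollary}
\begin{proof}
Let $\tau$ be such a transduction. A set of boxes of $\tau(t)$ is a tuple of sets of nodes of
$t$, and its size is the sum of their sizes. By backwards translation~\cite{CE},
$P_\psi(\tau(t))$ is the polynomial of a computable MSO formula on $t$, with some indeterminates
identified. Trees are built by disjoint unions and quantifier-free redefinitions. So the proof
of Lemma~\ref{lem:bilinear} gives an automaton computing this polynomial. Apply
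Theorem~\ref{thm:complete} and Hilbert's method.
\end{proof}

The inputs may also range over graphs of a given treewidth, because these are the images of
trees under an MSO transduction~\cite{CE}.

\subsection{Higher-order state}

The restriction on the state in Theorem~\ref{thm:decidable} cannot be relaxed by even one order.
Our proof represents a conjunction of disequalities by a product, as in~\cite{BDSW}. It stores
such a product as a function and evaluates it later, as in~\cite{BPS}. It detects lossy zero
tests by a budget, as in~\cite{DFS}.

\begin{theorem}[Undecidability]\label{thm:undecidable}
Take the signature with gates $i:I\to\alpha$, $g:\alpha\to\alpha$ and $o:\alpha\to I$. Equality
of families with state of order 1 is undecidable, even for families that do not use
$\mathrm{rec}$.
\end{theorem}
\begin{proof}
It is undecidable whether a two-counter machine has a run from $(q_0,0,0)$ to $(q_h,0,0)$. Given
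such a machine, add a third counter $b$ and reinterpret the transitions as follows:
\begin{itemize}
\item an increment of $c_j$ requires $b\neq0$, and moves one unit from $b$ to $c_j$;
\item a decrement of $c_j$ requires $c_j\neq0$, and moves one unit from $c_j$ to $b$;
\item a zero test of $c_j$ requires nothing, and sets $c_j$ to $0$.
\end{itemize}
Start with $(b,c_1,c_2)=(n,0,0)$. The counters stay non-negative and their sum never increases.
The sum decreases exactly when a zero test is taken wrongly. So the original machine has the
required run if and only if, for some $n\ge1$, the new machine reaches $q_h$ with
$b\notin\{0,\dots,n-1\}$.

Represent $p\in\mathbb N$ by $g^p:\Diag(\alpha,\alpha)$, so that addition is composition. The
scalars $o\circ g^p\circ i$ freely generate the commutative monoid $\M(I,I)$. We identify this
monoid with the additive monoid $\mathbb N[X]$, sending $o\circ g^p\circ i$ to $X^p$.

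Consider a pair $F^0,F^1$ of functions of type
$!\bigl(\Diag(\alpha,\alpha)^{\otimes7}\multimap\Diag(I,I)\bigr)$. We say that it
\emph{represents} a predicate $R$ on $\Z^3$ if
\[
F^0(x,\bar y)-F^1(x,\bar y)=X^x\,h(\bar y)\qquad\text{for all }x,y_1,\dots,y_6\in\mathbb N,
\]
where $h(\bar y)\in\Z[X]$ is non-zero exactly when $R(y_1-y_2,\,y_3-y_4,\,y_5-y_6)$ holds.

The pair $(X^x,0)$ represents true, and $(0,0)$ represents false. To precompose $R$ with an
increment, a decrement or a reset, we substitute for the arguments $\bar y$. To conjoin a test
$u\neq v$, where $u$ and $v$ are sums of arguments $y_j$ and stored numbers, we pass to
\[
\tilde F^e(x,\bar y)=F^e(x+u,\bar y)+F^{1-e}(x+v,\bar y)\qquad(e=0,1).
\]
This multiplies $h$ by $X^u-X^v$, and $\Z[X]$ has no zero divisors. All these operations are
definable in the calculus without $\mathrm{rec}$.

The state holds a number $n$, a pair $Z$, and a pair $F_q$ for each control state $q$. The
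alphabet has one letter of rank $0$, which sets $n=0$, makes $Z$ true, and makes every $F_q$
false. The other letters have rank $1$:
\begin{itemize}
\item The letter $\#$ conjoins $b\neq n$ to $Z$, and then increments $n$. It sets $F_{q_h}$ to
the new $Z$, and makes the other $F_q$ false.
\item Each transition from $q$ to $q'$ is a letter. It sets $F_q$ to the conjunction of the
transition's guard with the old $F_{q'}$ precomposed with its update. It makes the other pairs
$F_{q''}$ false, and leaves $n$ and $Z$ unchanged.
\end{itemize}
By induction, $Z$ represents $b\notin\{0,\dots,n-1\}$. Each $F_q$ is either false, or says that
one particular sequence of transitions from $q$ to $q_h$ can be executed and ends with $Z$ true.
Every such sequence arises, for every $n\ge1$.

For $e=0,1$, let the $e$-th family output $F^e_{q_0}(0,n,0,0,0,0,0)$. The two families differ at
some tree exactly when the original machine has the required run.
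\end{proof}

\section{Conclusion and Future Work}

We constructed a compositional polynomial invariant that is complete for string diagrams of
bounded width. With it, we decided equality of ECLNL families whose state consists of diagrams,
and we showed that one further order of state makes the problem undecidable. In the single-wire
case, we showed that traces of matrices of a fixed size separate cyclic words and conjugacy
classes of free groups.

Several questions remain open. Our proof uses the numbering of ports in Lemma~\ref{lem:code}. It
therefore does not cover diagrams modulo the symmetry of spiders, or the equivalence problem
of~\cite{BS} for arbitrary graphs of bounded treewidth. Beyond the single-wire case, our invariant
is not given by an interpretation of the gates in vector spaces of fixed dimension, so Selinger's
question is still open for general diagrams. We do not know whether the dimensions 6 and 12 are
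optimal. Finally, the formula $\psi$ is very large, and a practical equivalence checker would need
a more economical invariant.

\end{document}
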